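# Vanishing of cyclotomic μ-invariants at the primes 2 and 3

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ be $2$ or $3$. We prove Greenberg's $\mu=0$ conjecture and Conjecture A of Coates and Sujatha at $p$ for elliptic curves over $\mathbb Q$, with no hypothesis on the mod $p$ representation. We also prove Iwasawa's $\mu=0$ conjecture at $p$ for every abelian extension of an imaginary quadratic field, and at $2$ for every cubic field.

## 1. Introduction

Let $\mathbb Q_\infty$ be the cyclotomic $\mathbb Z_p$-extension of $\mathbb Q$, with Galois group $\Gamma$, and put $\Lambda=\mathbb Z_p[[\Gamma]]$. Let $E/\mathbb Q$ be an elliptic curve with good ordinary or multiplicative reduction at $p$. Write $X(E)$ for the Pontryagin dual of $\mathrm{Sel}_{p^\infty}(E/\mathbb Q_\infty)$. Write $L_p(E)\in\Lambda[1/p]$ for the $p$-adic $L$-function, normalized by the Néron period $\Omega_E=\int_{E(\mathbb R)}|\omega_E|$.

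Stevens [St] studied parametrizations by $X_1(N)$ in order to control the powers of $p$ in such normalized $L$-values. Česnavičius [Ce1, Ce2] proved that the Manin–Stevens constant is a unit at every semistable prime, including $2$. Chi, Liu and Nie [CLN] have since proved the conjectures of Manin and Stevens on this constant in full. So the Néron period is the correct normalization. The deeper question is whether $L_p(E)$, so normalized, can be divisible by $p$. It belongs with three conjectures.

* **Iwasawa.** For every number field $F$, the $\mu$-invariant $\mu_p(F)$ of the class groups in the cyclotomic $\mathbb Z_p$-extension of $F$ is zero.
* **Greenberg** [Gr, Conj. 1.11]. Some curve $E'$ isogenous to $E$ has $\mu(X(E'))=0$.
* **Coates–Sujatha** [CS, Conj. A]. The dual of the fine Selmer group of any elliptic curve over the cyclotomic $\mathbb Z_p$-extension is finitely generated over $\mathbb Z_p$.

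Here the *fine Selmer group* $\mathrm{Sel}_0$ consists of the classes that are trivial at all places.

### Previous results

Ferrero and Washington [FW] proved Iwasawa's conjecture for abelian fields, and Iwasawa [Iw] showed how to pass to $p$-extensions. To my knowledge, the other known cases rest on conditions on the class groups or units of the individual field.

When $E[p]$ is reducible, Greenberg and Vatsal [GV] proved part of Greenberg's conjecture. Recent preprints of Lin and Yin treat the reducible case for odd $p$ [LY1] and for good ordinary reduction at $2$ [LY2]. The reducible case of Conjecture A over $\mathbb Q$ comes from [FW]; see [CS, LY2].

In the generic case, where $E[p]$ is absolutely irreducible, I know of no prime at which either conjecture had been proved. Vanishing of $\mu$ propagates in Hida families [EPW], and a fixed curve has $\mu\le1$ at almost all good ordinary primes [Ch]. Burungale and Tian [BT] record that the vanishing of $\mu$ at $2$ is not known when $\mathbb Q(E[2])$ has group $S_3$.

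### Results

**Theorem A.** *Let $p\in\{2,3\}$. Let $E/\mathbb Q$ have conductor $N$ and good ordinary or multiplicative reduction at $p$, and suppose that $E$ is the $X_1(N)$-optimal curve in its isogeny class. Then $X(E)$ is finitely generated over $\mathbb Z_p$, and $L_p(E)\in\Lambda\smallsetminus p\Lambda$.*

So Greenberg's conjecture holds at $2$ and $3$, in both its algebraic and its analytic form. If $E[p]$ is irreducible, the conclusion holds for every curve in the class, since these curves are linked by isogenies of degree prime to $p$.

**Theorem B.** *We have $\mu_p(F)=0$ in the following cases.*

1. *$p\in\{2,3\}$, and $F$ is a finite abelian extension of an imaginary quadratic field.*
2. *$p=2$, and $F$ is a cubic field, a quartic field with a real place, or a totally real finite abelian extension of a real quadratic field.*

**Theorem C.**

1. *Let $p\in\{2,3\}$. For every elliptic curve $E/\mathbb Q$, with any reduction at $p$, the dual of $\mathrm{Sel}_0(\mathbb Q_\infty,E[p^\infty])$ is finitely generated over $\mathbb Z_p$.*
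2. *Let $p$ be any prime. Let $\bar\rho$ be an absolutely irreducible two-dimensional representation of $G_{\mathbb Q}$ over a finite field of characteristic $p$, assumed odd if $p>2$. Then $\mathrm{Sel}_0(\mathbb Q_\infty,\bar\rho(j))$ is finite for some even $j$. In particular, $\mathrm{Sel}_0(\mathbb Q_\infty,\bar\rho)$ is finite if $p\le3$.*

I do not prove the three conjectures for $p\ge5$. The method produces a nonzero class over $\mathbb Q(\mu_{p^\infty})^+$, and this field equals $\mathbb Q_\infty$ only for $p\le3$.

### Method and credits

Section 2 shows that a non-Eisenstein modular symbol mod $p$ is not constant on $\mathbb Z[1/p]$, whatever power of $p$ divides its level. The idea of proving non-vanishing mod $p$ by generating homology with special symbols goes back to Ash and Stevens [AS]. Kim and Sun [KS] studied prime-power denominators and their bearing on analytic $\mu$-invariants of Teichmüller twists, and I claim no priority for the analytic assertion of Theorem A when $p=3$ is good and $E[3]$ is irreducible. The treatment of levels divisible by $p$ is modelled on Paškūnas [Pa].

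Section 3 shows that Kato's zeta class is nonzero mod $p$, by pairing it with local points. The points come from the $q$-expansion argument that proves the integrality of the Manin–Stevens constant, combined with ideas of Honda [Ho] and Kobayashi [Ko]. No factor of $2$ is lost.

Section 4 gives a short Euler system argument over a field of Laurent series in characteristic $p$. Kolyvagin's method [Ru] needs a Galois element with one-dimensional coinvariants, which may not exist for dihedral images. Our argument needs only irreducibility. Sections 5 and 6 deduce the theorems.

## 2. Modular symbols with $p$-power denominators

Until Section 6, $p$ is arbitrary unless stated otherwise. Put $R=\mathbb Z[1/p]$, and let $p^{n(x)}$ be the denominator of $x\in R$. Put $u(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$. Let $M\ge1$ be prime to $p$. We use the following form of the congruence subgroup property.

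**Theorem** (Vaserstein [Va], Liehl [Li]). *The matrices $u(x)$ with $x\in R$ and $\left(\begin{smallmatrix}1&0\\y&1\end{smallmatrix}\right)$ with $y\in MR$ generate the group of elements of $\mathrm{SL}_2(R)$ congruent to $\left(\begin{smallmatrix}1&*\\0&1\end{smallmatrix}\right)$ modulo $MR$.*

Let $\mathcal G\subset\mathrm{GL}_2(R)$ be the group of matrices with lower left entry in $MR$. The first column of $g\in\mathcal G$ is $p^j$ times a primitive integer vector. Hence
$$g=g_0b,\qquad g_0\in\Gamma_0(M),\quad b=\begin{pmatrix}p^j&*\\0&*\end{pmatrix}\in \mathrm{GL}_2(R).\tag{2.1}$$

**Lemma 2.1.** *Let $A$ be an abelian group and $\theta\in A$. Suppose that $\Phi:\mathbb P^1(\mathbb Q)\to A$ satisfies*
$$\Phi(g_0x)=\Phi(g_00)+n(x)\theta\qquad(g_0\in\Gamma_0(M),\ x\in R).$$
*Then $\Phi(g0)=\Phi(0)$ for all $g\in\Gamma_1(M)$.*

*Proof.* For $g\in\mathcal G$ of determinant $1$, let $o(g)$ be the least $p$-adic valuation of an entry in its second column. Put $h(g)=\Phi(g0)+o(g)\theta$. This depends only on the second column, so it is invariant under right multiplication by lower unipotent matrices.

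In the notation of (2.1), the second column is $p^{-j}g_0\binom x1$ for some $x\in R$. Thus $o(g)=-j-n(x)$ and $h(g)=\Phi(g_00)-j\theta$. This is invariant under right multiplication by $u(R)$.

By the theorem above, $h$ is constant on $\Gamma_1(M)$, where $o$ vanishes. ∎

Now let $A$ be a finite module over a commutative ring. A *symbol of level $N$* is a function $\Phi:\mathbb P^1(\mathbb Q)\to A$ such that $\Phi\circ g-\varepsilon(g)\Phi$ is constant for each $g\in\Gamma_0(N)$. Here $\varepsilon$ is some character of $\Gamma_0(N)/\Gamma_1(N)$.

A symbol is invariant under each unipotent element of $\Gamma_1(N)$, as one sees by evaluating at the fixed cusp. Modulo constants there are only finitely many symbols of given level and character. Indeed, a symbol is determined modulo constants by the values $\Phi(g0)-\Phi(g\infty)$ on coset representatives $g$ of $\Gamma_0(N)$ in $\mathrm{SL}_2(\mathbb Z)$.

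**Lemma 2.2.** *If a symbol $\Phi$ of level $Mp$ is constant on $R$, then $\Phi(g0)=\Phi(0)$ for all $g\in\Gamma_1(M)$.*

*Proof.* For a cusp $y=g_0\infty$ with $g_0\in\Gamma_0(M)$, put $H_y=g_0R$. By (2.1), $gH_y=H_{gy}$ for all $g\in\mathcal G$. By Lemma 2.1 with $\theta=0$, it suffices to show that $\Phi$ is constant on each $H_y$. These cusps $y$ form two $\Gamma_0(Mp)$-orbits, represented by $\infty$ and $1/M$.

Let $\mathcal V$ be the finite group of symbols, modulo constants, that have the level and character of $\Phi$ and are constant on $R$. It is stable under
$$(U\Psi)(x)=\sum_{i \bmod p}\Psi((x+i)/p).$$
Every $\Psi\in\mathcal V$ is constant on $H_y$ whenever $Mp$ divides the denominator of $y$.

Define $\Psi^\natural(t)=\Psi(t/(Mt+1))$ for $t\in R$. This is the restriction of $\Psi$ to $H_{1/M}$. It has period $p$, because the conjugate of $u(p)$ by $\left(\begin{smallmatrix}1&0\\M&1\end{smallmatrix}\right)$ lies in $\Gamma_1(Mp)$.

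Take $r\geq 1$ with $p^r\equiv1\pmod M$, and put $i_r=(p^r-1)/M$. The denominator of $(1/M+i)/p^r$ is divisible by $Mp$ unless $i\equiv i_r \pmod {p^r}$. So all terms but one in the sum defining $U^r\Psi$ are constant on $H_{1/M}$. The remaining term gives
$$(U^r\Psi)^\natural(t)=\Psi^\natural(p^rt+i_r)+\text{constant}.\tag{2.2}$$
In particular, $(U^r\Psi)^\natural$ has period $p^{1-r}$.

Since $\mathcal V$ is finite, there is such an $r$ for which $U^r\Phi=U^{r'}\Phi$ in $\mathcal V$ for arbitrarily large $r'$ with $p^{r'}\equiv1\pmod M$. Then $(U^r\Phi)^\natural$ is invariant under all translations by $R$, so it is constant. By (2.2), $\Phi^\natural$ is constant. ∎

**Proposition 2.3.** *Let $k$ be a finite field of characteristic $p$, and suppose that $p\mid N$. Let $\Phi$ be a nonconstant $k$-valued symbol of level $N$ that is constant on $R$. If $\ell\equiv1\pmod N$ is prime and $T_\ell\Phi=b_\ell\Phi$ modulo constants, then $b_\ell=2$.*

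*Proof.* Write $N=Mp^s$ with $p\nmid M$, and put $\Phi'(x)=\Phi(x/p^{s-1})$. Let $\Gamma'\subset\Gamma_0(Mp)$ consist of the matrices whose upper right entry is divisible by $p^{s-1}$. This group acts on $\Phi'$ by scalars modulo constants, and $\Gamma_0(Mp)=\Gamma'u(\mathbb Z)$. So the $k[\Gamma_0(Mp)]$-module $\mathcal B$ generated by $\Phi'$, modulo constants, is spanned by the translates $\Phi'(x+j)$ with $j\in\mathbb Z$.

The normal subgroup $\Gamma_1(Mp)\cap\Gamma(p^s)$ acts trivially on $\mathcal B$. Hence $\Gamma_1(Mp)$ acts through a finite $p$-group, and fixes some nonzero $\Psi\in\mathcal B$. Since $\mathcal B$ is cyclic over $k[u(1)]$, its $u(1)$-invariants have dimension at most one. So $k\Psi$ is the whole space of $\Gamma_1(Mp)$-invariants, and it is stable under $\Gamma_0(Mp)$.

Thus $\Psi$ is a nonconstant symbol of level $Mp$ that is constant on $R$. By Lemma 2.2, it is $\Gamma_1(Mp)$-invariant as a function.

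On functions of period $N$, put
$$(T_\ell\Psi)(x)=\Psi(\ell x)+\sum_{i\bmod\ell}\Psi\Big(\frac{x+iN}{\ell}\Big).$$
On $\Phi$ this is the usual Hecke operator. It is compatible with the rescaling $\Phi\mapsto\Phi'$, and it commutes with integer translations because $\ell\equiv1\pmod N$. Hence $T_\ell\Psi=b_\ell\Psi$ modulo constants.

On the other hand, the $\ell+1$ cusps on the right are represented by primitive vectors congruent mod $N$ to one representing $x$. They are therefore $\Gamma(N)$-equivalent to $x$. So $T_\ell\Psi=(\ell+1)\Psi=2\Psi$. ∎

For a function $\Phi$ on $R$, put
$$\partial\Phi(x,y)=\Phi(x+y)-\Phi(x)-\Phi(y)+\Phi(0).$$
Since $R$ is $p$-divisible, every homomorphism from $R$ to a finite $p$-group is zero. Therefore
$$\text{if $\Phi$ has values in a finite $p$-group and }\partial\Phi=0,\text{ then $\Phi$ is constant on }R.\tag{2.3}$$

## 3. Kato's class is nonzero modulo $p$

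### 3.1. Notation

Let $f=\sum a_mq^m$ be a newform of weight $2$, level $N$ and character $\varepsilon$, with coefficient field $K_f\subset\mathbb C$. Put $f^*=\sum b_mq^m$ with $b_m=\bar a_m$. Fix a place $\lambda\mid p$ of $K_f$, with completed ring of integers $O$, uniformizer $\varpi$ and residue field $k$.

Let $X=X_1(N)$ be the model over $\mathbb Q$ that classifies points of order $N$, as in [Ka1]. Let $Y$ be the open modular curve and $J$ the Jacobian. Let $w$ be the involution $\tau\mapsto-1/N\tau$ of $X(\mathbb C)$. We write $\iota$ for complex conjugation, which commutes with $w$.

The cusp $0$ is rational, with local parameter $t=q\circ w$. The differential
$$\omega=w^*\Big(f^*\frac{dq}q\Big)=\sum b_mt^m\frac{dt}t\ \in H^0(X,\Omega^1)\otimes K_f$$
spans the $f$-eigenline.

Let $V\subset H^1(X(\mathbb C),K_f)$ be the two-dimensional $f$-eigenspace. It maps isomorphically onto the $f$-quotient of $H^1(Y(\mathbb C),K_f)$ used by Kato. The form
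$$\beta(v,v')=\int_{X(\mathbb C)}v\wedge w^*v'$$
is alternating and nondegenerate on $V$. Poincaré duality gives a map
$$\delta:H_1(X(\mathbb C),\text{cusps};\mathbb Z)\cong H^1(Y(\mathbb C),\mathbb Z)\to V,\qquad \beta(\delta(C),v)=\int_Cw^*v .$$

Let $\mathcal L\subset V_\lambda$ be the $O$-span of the image of $\delta$. This is Kato's lattice $V_{O_\lambda}(f)$. Let $\mathcal L_X\subset\mathcal L$ be the $O$-span of $\delta(H_1(X(\mathbb C),\mathbb Z))$. Both lattices are Galois stable.

For $0\ne\gamma\in V^+=V^{\iota=1}$, define $\Omega_\gamma$ by $\frac12(\omega+\iota^*\omega)=\Omega_\gamma\gamma$. Put
$$\Phi_\gamma(x)=\beta(\delta\{\infty,x\},\gamma)=\frac1{2\Omega_\gamma}\Big(\int_\infty^x+\int_\infty^{-x}\Big)f^*\frac{dq}q .$$
This is a multiple of the even modular symbol of $f^*$. For $x\in\mathbb Q$,
$$\Phi_\gamma(x)=\Omega_\gamma^{-1}\sum_{m\ge1} b_m\cos(2\pi mx)\,m^{-s}\Big|_{s=1}.\tag{3.1}$$

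### 3.2. Kato's theorems

Write $\zeta_m=e^{2\pi i/m}$, and let $\sigma_a$ raise roots of unity to the $a$-th power. For $m$ prime to $p$, put
$$\mathbf H(m)=\varprojlim_nH^1(\mathbb Q(\zeta_{mp^n}),\mathcal L(1)),$$
where ramification is restricted to $mpN\infty$. This module has no $\varpi$-torsion, since the norm limit of the groups $H^0$ with finite coefficients is zero. We use the following results from [Ka1], which hold for every $p$.

**(K1)** [Ka1, Thm. 12.5(1)]. There is a class $z_\gamma=(z_{\gamma,n})\in\mathbf H(1)[1/p]$, linear in $\gamma\in V^+$, with $\exp^*(z_{\gamma,n})=\xi_n\omega$ for some $\xi_n\in K_f\otimes\mathbb Q(\zeta_{p^n})$. For each character $\chi$ mod $p^n$,
$$\sum_a\chi(a)\sigma_a(\xi_n)=\begin{cases}L_{(p)}(f^*,\chi,1)/\Omega_\gamma&\text{if $\chi$ is even},\\0&\text{if $\chi$ is odd}.\end{cases}$$
The subscript means that the Euler factor at $p$ is removed.

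**(K2)** [Ka1, Thms. 6.6 and 9.7, Prop. 8.12, Lemma 13.10]. Suppose that $\gamma\in V^+\cap\mathcal L$. Fix $c>1$ with $c\equiv1\pmod{6pN}$, and put
$$\nu_0=(c^2-c\sigma_c)^2\prod_{\ell\mid N,\ \ell\ne p}(1-b_\ell\ell^{-1}\sigma_\ell^{-1}).$$
Then $\nu_0z_\gamma\in\mathbf H(1)$. For each prime $\ell\nmid cpN$ there is a class $Z_\ell\in\mathbf H(\ell)$ with corestriction
$$(1-b_\ell\ell^{-1}\sigma_\ell^{-1}+\bar\varepsilon(\ell)\ell^{-1}\sigma_\ell^{-2})\,\nu_0z_\gamma ,$$
and the dual exponentials of $Z_\ell$ have zero component at every odd character.

To obtain these classes, write $\gamma$ as a $\lambda$-integral combination of the Manin symbols $\delta(f,1,\xi)$, with $\xi\in\mathrm{SL}_2(\mathbb Z)$. Then take the same combination of Kato's integral classes ${}_{c,c}z^{(p)}_m(f,1,1,\xi,\mathrm{prime}(mpN))$.

**(K3)** An element of $\mathbf H(m)[1/p]$ whose dual exponentials vanish at every layer is zero. This follows by applying [Ka1, Thms. 12.4(2) and 12.5] to the twists of $f$ by characters mod $m$. The Iwasawa cohomology of each twist is torsion-free of rank one, and almost all of its twisted $L$-values are nonzero [Ka1, Thm. 13.5].

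By (K3), both $z_\gamma$ and $Z_\ell$ are fixed by $\sigma_{-1}$. The lattice $\mathcal L(1)$ has no invariants over any number field. So, by inflation–restriction, these classes are the restrictions of unique norm-compatible classes $z_\gamma^+$ and $Z_\ell^+$ over the maximal real subfields. This descent preserves integrality and the relation in (K2), even when $p=2$.

### 3.3. Local points

Let $K_n=\mathbb Q_p(\zeta_{p^n})$ with $n\ge2$, and let $\mathfrak m_n$ be its maximal ideal. Let $\widehat J$ be the formal group of the Néron model of $J$ over $\mathbb Z_p$.

The curve $X$ has a smooth model over $\mathbb Z$ whose completion along the cusp $0$ is $\mathrm{Spf}\,\mathbb Z[[t]]$; see the proofs of [St, Thm. 1.6] and [CES, Lemma 6.1.6]. The Néron mapping property therefore gives a morphism $P:\mathrm{Spf}\,\mathbb Z_p[[t]]\to\widehat J$ with $P(0)=0$ and
$$\log_\omega P(t)=G(t):=\sum_{m\ge1}\frac{b_m}mt^m .$$

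**Lemma 3.1.** *Let $g\in t^2O[[t]]$ and $\zeta=\zeta_{p^n}$. There is a point $P_g\in\widehat J(\mathfrak m_n)\otimes_{\mathbb Z_p}O$ with*
$$\log_\omega P_g=\sum_{j=0}^{n-1}\frac{b_{p^j}}{p^j}\,g(\zeta^{p^j}-1).$$

*Proof.* Put $e=\bar\varepsilon(p)$, which is $0$ if $p\mid N$. Let $\varphi$ be the substitution $t\mapsto(1+t)^p-1$, and put
$$\mathcal D=1-\frac{b_p}p\varphi+\frac ep\varphi^2,\qquad G_r(t)=G(t^r).$$
The Hecke recursion gives
$$G_r(t)-\frac{b_p}pG_r(t^p)+\frac epG_r(t^{p^2})=\sum_{p\nmid m}\frac{b_m}mt^{rm}\in O[[t]].$$

We have $G_r'\in O[[t]]$ and $\varphi^j(t)\equiv t^{p^j}\pmod p$. Also $p^i/i\in p\mathbb Z_p$ for all $i\ge1$, including when $p=2$. Taylor's formula therefore gives $\varphi^jG_r-G_r(t^{p^j})\in pO[[t]]$. Hence $\mathcal DG_r\in O[[t]]$.

For $r\ge2$, the leading term of $\mathcal DG_r$ is $(1-b_pp^{r-1}+ep^{2r-1})t^r$, and its coefficient is a unit. So $g=\sum_{r\ge2}c_r\mathcal DG_r$ for some $c_r\in O$. Put
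$$h=\sum_{r\ge2} c_rG_r,\qquad P_g=\sum_{r\ge2} c_rP((\zeta-1)^r).$$
The second sum converges, and $h$ converges on the open unit disc. We have $\log_\omega P_g=h(\zeta-1)$.

Finally, $\mathcal Dh=g$, and the formal inverse of $\mathcal D$ is $\sum_jb_{p^j}p^{-j}\varphi^j$. Since $h(0)=0$, the series $\varphi^jh$ vanishes at $\zeta-1$ for $j\ge n$. This gives the stated value of $h(\zeta-1)$. ∎

Regard $V_\lambda$ as a space of linear forms on $T_pJ$. The Kummer map and local duality give a pairing $\langle z,Q\rangle$ between $H^1(K_n,V_\lambda(1))$ and $\widehat J(\mathfrak m_n)\otimes O$. With a suitable choice of sign,
$$\langle z,Q\rangle=\mathrm{Tr}_{K_n/\mathbb Q_p}(\xi\log_\omega Q)\quad\text{when }\exp^*z=\xi\omega\tag{3.2}$$
by [BK, §§3.10–3.11] and [Ka2, II, Thm. 1.4.1].

The value of $v\in V_\lambda$ on a closed cycle $C$ is $\beta(\delta(w_*C),v)$. So, for every stable lattice $\mathcal M\subset V_\lambda$,
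$$\langle z,Q\rangle\in\beta(\mathcal L_X,\mathcal M)\quad\text{if $z$ comes from }H^1(K_n,\mathcal M(1)).\tag{3.3}$$

Let $O[[\mathbb Z_p^\times]]$ act on functions on $R/\mathbb Z$ by $(\sigma_a\Phi)(x)=\Phi(a^{-1}x)$.

**Proposition 3.2.** *For $x,y\in p^{-n}\mathbb Z$ there is a point $Q_{x,y}\in\widehat J(\mathfrak m_n)\otimes O$ such that*
$$\langle\nu z_{\gamma,n},Q_{x,y}\rangle=\partial(\nu\Phi_\gamma)(x,y)\qquad\text{for all }\nu\in O[[\mathbb Z_p^\times]].$$

*Proof.* Take $Q_{x,y}=P_g$ with
$$g=((1+t)^{p^nx}-1)((1+t)^{p^ny}-1).$$
Then $g(\zeta^{p^j}-1)$ is obtained by applying $\partial$ to the function $x\mapsto e^{2\pi ip^jx}$.

By (K1) and Fourier inversion,
$$\sigma_a(\xi_n)=\frac1{2\Omega_\gamma}\sum_{m\equiv\pm a\ (p^n)}b_mm^{-s}\Big|_{s=1}.$$
Hence, for $x\in p^{-n}\mathbb Z$,
$$\mathrm{Tr}(\xi_ne^{2\pi ix})=\Omega_\gamma^{-1}\sum_{p\nmid m}b_m\cos(2\pi mx)\,m^{-s}\Big|_{s=1}.$$
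Insert Lemma 3.1 into (3.2). Since $b_{p^j}b_m=b_{p^jm}$ for $p\nmid m$, the sum over $j$ restores the terms of (3.1) with index divisible by $p$. Terms with index divisible by $p^n$ are killed by $\partial$. This proves the formula for $\nu=1$.

The general case follows from $\mathrm{Tr}(\sigma_a(\xi)\xi')=\mathrm{Tr}(\xi\,\sigma_a^{-1}\xi')$. ∎

### 3.4. Non-vanishing

Put $\bar\Lambda=k[[\Gamma]]$, and let $\kappa:G_{\mathbb Q}\to\Gamma\subset\bar\Lambda^\times$ be the tautological character. Every element of $\Gamma$ other than $1$ is transcendental over $k$.

Put $B=\mathcal L(1)/\varpi$. Let $\Sigma$ be the set of primes dividing $cpN$, and let $G_\Sigma$ be the Galois group of the maximal extension of $\mathbb Q$ unramified outside $\Sigma\cup\{\infty\}$. With ramification so restricted, Shapiro's lemma gives
$$\varprojlim_nH^1(\mathbb Q(\zeta_{p^n})^+,B)=\bigoplus_jH^1(G_\Sigma,B(j)\otimes\bar\Lambda(\kappa^{-1})).\tag{3.4}$$
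Here $j$ runs over the classes of even integers mod $p-1$. Only $j=0$ occurs if $p\le3$.

By transcendence, $\nu_0$ and the Euler factors in (K2) act on each summand through nonzero elements of $\bar\Lambda$.

**Theorem 3.3.** *Suppose that $B$ is absolutely irreducible, and that $\gamma\in V^+$ lies in $\mathcal L\smallsetminus\varpi\mathcal L$. Then $z_\gamma^+$ is integral, and its reduction in (3.4) is not $\bar\Lambda$-torsion.*

*Proof.* The module (3.4) is $\bar\Lambda$-torsion-free, because $H^0(\mathbb Q,B(j))=0$. So $\nu_0$ acts injectively on it. It contains the integral Iwasawa cohomology modulo $\varpi$. Since $\nu_0z_\gamma^+$ is integral, it follows that $z_\gamma^+$ is integral. It remains to show that $z_\gamma^+$ is not divisible by $\varpi$.

Let $\beta_0$ generate $\beta(\mathcal L,\mathcal L)$. Since $\beta$ is alternating and $\mathcal L$ has rank two, $\beta/\beta_0$ is a perfect pairing on $\mathcal L$. So $\Phi=\Phi_\gamma/\beta_0 \bmod\varpi$ is a nonconstant $k$-valued symbol of level $pN$, with Hecke eigenvalues $b_\ell$ for $\ell\nmid pN$.

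Suppose that $\varpi$ divides $z_\gamma^+$. Then Proposition 3.2 and (3.3), with $\mathcal M=\varpi\mathcal L$, give $\partial\Phi=0$. By (2.3) and Proposition 2.3, $a_\ell=b_\ell\equiv2\pmod\varpi$ for all primes $\ell\equiv1\pmod{pN}$.

By Chebotarev's theorem, every element of $G_{\mathbb Q(\mu_{pN})}$ then has trace $2$ and determinant $1$ on $B$. So this normal subgroup acts through a $p$-group, and has nonzero invariants. By irreducibility it acts trivially. Then $G_{\mathbb Q}$ acts through an abelian quotient, which contradicts absolute irreducibility. ∎

## 4. An Euler system argument in characteristic $p$

In this section $k$ is any finite field of characteristic $p$, and $\mathbb K$ is the fraction field of $\bar\Lambda=k[[\Gamma]]$. Let $\Sigma$ be a finite set of primes containing $p$, and let $B$ be any finite-dimensional $k$-representation of $G_\Sigma$. Put
$$B^*=\mathrm{Hom}_k(B,k(1)),\qquad B\langle\kappa^{\pm1}\rangle=B\otimes_k\mathbb K(\kappa^{\pm1}).$$
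Cohomology is continuous. The duality theorems and Euler characteristic formulas hold for these coefficients, by passage to the limit from finite modules.

The character $\kappa$ has infinite image on the decomposition group at each finite place $v$. So the local groups $H^0$ and $H^2$ of $B\langle\kappa^{\pm1}\rangle$ vanish at $v$. The local $H^1$ vanishes for $v\ne p$, and has dimension $\dim B$ for $v=p$.

Define
$$\mathcal S(B)=\ker\big(H^1(G_\Sigma,B\langle\kappa\rangle)\to H^1(\mathbb Q_p,B\langle\kappa\rangle)\big).$$
Let $\mathcal S_0(B)\subset\mathcal S(B)$ consist of the classes that are also trivial at $\infty$. Neither space depends on $\Sigma$.

Shapiro's lemma identifies the cohomology of $B$ over $\mathbb Q_\infty$ with that of $B\otimes(\mathbb K/\bar\Lambda)(\kappa)$ over $\mathbb Q$, both globally and locally. The $\bar\Lambda$-coranks of these groups, and of the kernels of localization maps between them, are the dimensions of the corresponding $\mathbb K$-spaces. In particular,
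$$\mathrm{Sel}_0(\mathbb Q_\infty,B)\text{ is finite}\iff\mathcal S_0(B)=0.\tag{4.1}$$

For a prime $\ell\equiv1\pmod{2p}$, let $\mathbb Q(\ell)$ be the subfield of degree $p$ in $\mathbb Q(\mu_\ell)$. It is totally real.

**Proposition 4.1.** *Let $B$ be absolutely irreducible, put $W=B\langle\kappa^{-1}\rangle$, and let $\mathcal N\subset H^1(\mathbb R,W)$ be a subspace. Let $0\ne z\in H^1(G_\Sigma,W)$. Suppose that for every prime $\ell\equiv1\pmod{2p}$ outside $\Sigma$, the class $z$ is the corestriction of a class over $\mathbb Q(\ell)$ that is unramified outside $\Sigma\cup\{\ell,\infty\}$ and lies in $\mathcal N$ at every real place.*

*Then every $y\in\mathcal S(B^*)$ whose localization at $\infty$ is orthogonal to $\mathcal N$ is zero.*

*Proof.* Put $W^*=B^*\langle\kappa\rangle$, and write $(\ ,\ ):W\times W^*\to\mathbb K(1)$ for the natural pairing. Let $H\subset G_\Sigma$ be the open normal subgroup that fixes $B$, $\mu_{2p}$, and the $p$-th roots of all primes in $\Sigma$. Put $H_0=H\cap\ker\kappa$, and choose $\sigma\in H\smallsetminus H_0$.

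The operator $\sigma-1$ is invertible on $W$ and $W^*$. So we can represent $z$ and $y$ by cocycles with $z(\sigma)=0$ and $y(\sigma)=0$.

The class of $z\cup y$ is trivial at all finite places. The group
$$H^2(G_\Sigma,\mathbb K(1))=\mathrm{Br}(\mathbb Z[1/\Sigma])[p]\otimes\mathbb K$$
injects into the sum of the local groups at finite places. Hence $z\cup y=da$ for a continuous cochain $a:G_\Sigma\to\mathbb K(1)$. Explicitly,
$$a(gh)=a(g)+a(h)-(z(g),g\,y(h))\qquad(g,h\in H).\tag{4.2}$$

*Step 1. We show that*
$$a(g)=\big((g-1)^{-1}z(g),\,y(g)\big)\qquad\text{for all }g\in H\smallsetminus H_0.\tag{4.3}$$

By Chebotarev's theorem and continuity, we may assume that $g$ is a Frobenius element at a place above a prime $\ell\notin\Sigma$. Then $\ell\equiv1\pmod{2p}$, and every place in $\Sigma\cup\{\infty\}$ splits in $\mathbb Q(\ell)$.

By Shapiro's lemma, $z$ lifts to a class with coefficients in $W\otimes k[\mathrm{Gal}(\mathbb Q(\ell)/\mathbb Q)]$. Reduce it modulo the square of the augmentation ideal. We obtain a cocycle $z+\epsilon b$ of $G_{\Sigma\cup\{\ell\}}$ with values in $W\otimes k[\epsilon]/(\epsilon^2)$. The action on the second factor is by $1+\epsilon\chi$, where $\chi:\mathrm{Gal}(\mathbb Q(\ell)/\mathbb Q)\cong\mathbb F_p$.

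The cocycle condition says that $db=-\chi\cup z$. Therefore
$$\Theta=\chi\cup a-b\cup y$$
is a $2$-cocycle with values in $\mathbb K(1)$.

At a place in $\Sigma\cup\{\infty\}$, the character $\chi$ vanishes and $b$ is a cocycle. At a place in $\Sigma$, the class of $y$ is zero. At $\infty$, the class of $b$ lies in $\mathcal N$. So the invariants of $\Theta$ at all these places vanish. By reciprocity, its invariant at $\ell$ vanishes too.

On the decomposition group at $\ell$ we have $z=dv$, where $v=(g-1)^{-1}z(g)$. So $b-\chi\cup v$ is a cocycle there. It is a coboundary, because $H^1(\mathbb Q_\ell,W)=0$. Thus $\Theta$ is locally cohomologous to $\chi\cup(a-v\cup y)$.

The cochain $a-v\cup y$ is an unramified homomorphism, whereas $\chi$ is ramified. Their cup product vanishes only if that homomorphism is zero. Evaluating it at $g$ gives (4.3).

*Step 2. We deduce that $y=0$.* For $j\geq1$ we have $z(\sigma^j)=0$ and $y(\sigma^j)=0$, so (4.3) gives $a(\sigma^j)=0$. Let $h\in H_0$. Applying (4.2) and (4.3) to $h\sigma^j$, we find
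$$a(h)=(\kappa(\sigma)^{-j}-1)^{-1}(z(h),y(h))\qquad\text{for all }j\ge1.$$
The scalars for $j=1$ and $j=2$ are different, so $a(h)=0$. Now (4.2) gives
$$(z(h),y(h'))=0\qquad\text{for all }h,h'\in H_0.$$

The element $\sigma$ is central in $G_\Sigma/H_0$, and $\sigma-1$ is invertible on $W$ and $W^*$. So restriction to $H_0$ is injective on $H^1$ for both modules. The $\mathbb K$-span of $z(H_0)$ is therefore nonzero. It is $G_\Sigma$-stable, so it equals $W$. Hence $y(H_0)=0$, and the class $y$ is zero. ∎

## 5. Fine Selmer groups and class groups

**Theorem 5.1.** *Let $f$ and $B=\mathcal L(1)/\varpi$ be as in Section 3, with $B$ absolutely irreducible.*

1. *If $p$ is odd, then $\mathcal S(B^*(j))=0$ for some even $j$.*
2. *If $p=2$, then no nonzero element of $\mathcal S(B^*)$ is orthogonal at $\infty$ to the image of $H^1(\mathbb R,\mathcal L(1))$.*

*Proof.* By Theorem 3.3, some component of the reduction of $z_\gamma^+$ gives a nonzero class $z\in H^1(G_\Sigma,B(-j)\langle\kappa^{-1}\rangle)$, with $j$ even.

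Let $\ell\equiv1\pmod{2p}$ be a prime outside $\Sigma$. Corestrict $Z_\ell^+$ to the tower $\mathbb Q(\ell)\mathbb Q(\zeta_{p^n})^+$, reduce it mod $\varpi$, and take the same component. By (K2), the corestriction of the result to $\mathbb Q$ is a nonzero $\mathbb K$-multiple of $z$.

If $p=2$, the real localizations of this class lie in the $\mathbb K$-span $\mathcal N$ of the image of $H^1(\mathbb R,\mathcal L(1))$. If $p$ is odd, the cohomology at $\infty$ vanishes. In both cases Proposition 4.1 applies. ∎

We next record the formal facts that we need. A short exact sequence $0\to B'\to B\to B''\to0$ gives an exact sequence
$$0\to\mathcal S(B')\to\mathcal S(B)\to\mathcal S(B''),\tag{5.1}$$
because the global and $p$-adic groups $H^0$ vanish. The same holds for $\mathcal S_0$ if $\iota$ acts trivially on $B$, since $H^1(\mathbb R,B')\to H^1(\mathbb R,B)$ is then injective.

For a number field $F$, let $B_F=k[G_{\mathbb Q}/G_F]$. Then
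$$\mu_p(F)=0\iff\mathcal S_0(B_F)=0.\tag{5.2}$$
Indeed, $\mathrm{Sel}_0(\mathbb Q_\infty,B_F)$ is a finite sum of copies of $\mathrm{Hom}(X',k)$. Here $X'$ is the unramified Iwasawa module of $F\mathbb Q_\infty$ modulo the decomposition groups above $p$. There are finitely many of these groups, and each is procyclic. So (5.2) follows from (4.1).

**Lemma 5.2.** *Let $\psi:G_\Sigma\to k^\times$ be a character.*

1. *We have $\mathcal S(\psi)=0$.*
2. *If $\psi(\iota)=1$, then $H^1(G_\Sigma,\psi\langle\kappa^{-1}\rangle)$ injects into $H^1(\mathbb R,\psi\langle\kappa^{-1}\rangle)$.*

*Proof.* Embed $\psi$ in $B_F$ for a totally imaginary abelian field $F$. Then $\mathcal S(B_F)=\mathcal S_0(B_F)$, and this is zero by [FW] and (5.2). So (1) follows from (5.1).

The kernel in (2) is a Selmer group whose dual Selmer group is $\mathcal S(\psi^*)=0$. By the Poitou–Tate formula, the difference of their dimensions is a sum of local terms. These are $1$ at $p$, $-1$ at $\infty$, and $0$ elsewhere. So the kernel is zero. ∎

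**Proof of Theorem C(2).** By Serre's conjecture [KW, Ki], $\bar\rho$ is modular. It arises in weight two if we allow powers of $p$ in the level. This is the standard reduction of weight: the local system $\mathrm{Sym}^r\mathbb F_p^2$ becomes trivial at full level $p$, and a non-Eisenstein eigensystem survives restriction to that level.

After enlarging the residue field, we thus have $\bar\rho\cong B^*$ with $B$ as in Theorem 5.1. That theorem gives $\mathcal S_0(\bar\rho(j))=0$ for some even $j$. Now use (4.1). If $p\le3$, even Tate twists are trivial mod $p$. ∎

**Proof of Theorem B.** Let $G$ be the Galois group of the Galois closure of $F$. Choose $k$ large enough that all simple $k[G]$-modules are absolutely simple.

Suppose first that every simple $k[G]$-module is either a character, or two-dimensional with $\iota$ acting by a nonscalar matrix. A module $\bar\rho$ of the second kind is odd and has $H^1(\mathbb R,\bar\rho)=0$. Hence $\mathcal S(\bar\rho)=\mathcal S_0(\bar\rho)=0$ by Theorem C(2). Lemma 5.2 and (5.1) give $\mathcal S(B_F)=0$, so $\mu_p(F)=0$.

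This applies in case (1). There $G$ has an abelian subgroup of index two that does not contain $\iota$. The simple modules that are not characters are induced from characters of this subgroup, and $\iota$ interchanges the two lines.

Suppose next that $p=2$, that $F$ is totally real, and that all simple $k[G]$-modules have dimension at most two. The same argument then works with $\mathcal S_0$ in place of $\mathcal S$. This covers totally real abelian extensions of real quadratic fields. It also covers totally real cubic and quartic fields: in characteristic $2$, a simple module of a subgroup of $S_4$ factors through the image of that subgroup in $S_3$.

The remaining fields are cubic and quartic fields with exactly one complex place. For these, $\iota$ is a transposition. Either $G$ is a $2$-group, or $G$ is $S_3$ or $S_4$ and $\iota$ acts nontrivially on its two-dimensional simple module. So the first argument applies. ∎

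**Proposition 5.3.** *Let $p\in\{2,3\}$, and let $E/\mathbb Q$ be any elliptic curve. Put*
$$\mathcal C=\ker\big(H^1(\mathbb R,E[p])\to H^1(\mathbb R,E[p^\infty])\big).$$
*Then every $y\in\mathcal S(E[p])$ whose localization at $\infty$ lies in $\mathcal C\otimes\mathbb K$ is zero.*

*Proof.* If $E[p]$ is not absolutely irreducible, then $\mathcal S(E[p])=0$ by Lemma 5.2 and (5.1), after extending scalars.

Otherwise, let $f$ be the newform of $E$. Then $\mathcal L(1)\cong T_pE$ and $B^*\cong E[p]$. By local duality, $\mathcal C$ is the annihilator of the image of $H^1(\mathbb R,T_pE)$. So Theorem 5.1 applies. ∎

**Proof of Theorem C(1).** Consider the preimage of $\mathrm{Sel}_0(\mathbb Q_\infty,E[p^\infty])$ in the $\Sigma$-ramified cohomology of $E[p]$ over $\mathbb Q_\infty$. It surjects onto the $p$-torsion of the fine Selmer group. Its localization at $p$ has finite image, and its localizations at real places lie in $\mathcal C$. By Proposition 5.3, it has $\bar\Lambda$-corank zero, so it is finite. Nakayama's lemma finishes the proof. ∎

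## 6. Proof of Theorem A

Let $p\in\{2,3\}$, and let $E$ be as in Theorem A, with newform $f=f^*$. We have $\mathbb Z_p^\times=\{\pm1\}\times(1+2p\mathbb Z_p)$, and we identify $\Gamma$ with the second factor.

Since $E$ is the optimal quotient of $J$, the map $\delta$ identifies $T_pE$ with $\mathcal L_X(1)$. Choose $\gamma\in V^+$ generating $\mathcal L_X^+$, and let $\beta_X$ generate $\beta(\mathcal L_X,\mathcal L_X)$. Put
$$\Phi=\Phi_\gamma/\beta_X:\mathbb P^1(\mathbb Q)\to\mathbb Q_p.$$
This function is bounded and even, and $\Phi\circ g-\Phi$ is constant for each $g\in\Gamma_0(N)$. Since $\beta/\beta_X$ is perfect on $\mathcal L_X$,
$$\text{the values }\Phi(g0)-\Phi(0),\ g\in\Gamma_1(N),\text{ generate the $\mathbb Z_p$-module }\mathbb Z_p.\tag{6.1}$$

### 6.1. The measure

Let $\alpha$ be the unit root at $p$, so that $\alpha=a_p=\pm1$ in the multiplicative case. Put $e=1$ for good reduction and $e=0$ for multiplicative reduction. The formula
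$$\eta(a+p^n\mathbb Z_p)=\alpha^{-n}\Phi(a/p^n)-e\,\alpha^{-n-1}\Phi(a/p^{n-1})\qquad(n\ge1,\ p\nmid a)$$
defines an even bounded measure on $\mathbb Z_p^\times$ [MTT, I.10]. For good reduction, its total mass is $(1-\alpha^{-1})^2\Phi(0)$.

**Lemma 6.1.**

1. *The measure $\eta$ does not take all its values in $p\mathbb Z_p$.*
2. *Let $r\geq0$ and $\nu\in\Lambda\smallsetminus p\Lambda$. If $\partial(\nu\Phi)$ takes values in $p^r\mathbb Z_p$, then so does $\eta$.*

*Proof.* (1) Suppose that it does. Reduce $\Phi$ modulo $p\mathbb Z_p$, so that its values lie in a finite $p$-group.

In the good case, we obtain
$$\Phi(x)=\alpha^{-n(x)}\Phi(0)\quad(x\in R),\qquad(\alpha^{-1}-1)^2\Phi(0)=0.$$
Hence $\Phi(x)=\Phi(0)+n(x)\theta$ with $\theta=(\alpha^{-1}-1)\Phi(0)$. Lemma 2.1, with $M=N$, now contradicts (6.1).

In the multiplicative case, $\Phi$ vanishes on $R\smallsetminus\mathbb Z$. The indicator function $I$ of $\mathbb Z_{(p)}\subset\mathbb P^1(\mathbb Q)$ is $\Gamma_0(p)$-invariant. So $\Phi-\Phi(0)I$ is a symbol of level $N$ that vanishes on $R$. Lemma 2.2, with $M=N/p$, again contradicts (6.1).

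(2) By (2.3), the function $\Phi-\Phi(0)$ on $R/\mathbb Z$, taken modulo $p^r\mathbb Z_p$, is killed by $\nu$. It is also killed by a power of $p$. These two elements generate an ideal of finite index in $\Lambda$. So the function is invariant under an open subgroup of $\Gamma$, and the same holds for $\eta \bmod p^r\mathbb Z_p$.

A sufficiently small ball is then, for every $i$, a disjoint union of $p^i$ balls of equal measure modulo $p^r\mathbb Z_p$. Since the values lie in a finite $p$-group, its measure is zero modulo $p^r\mathbb Z_p$. ∎

### 6.2. Integrality of the zeta class

For a stable lattice $\mathcal M\subset V_\lambda$, let $\mathcal H(\mathcal M)$ be the Iwasawa cohomology $H^1$ of $\mathcal M(1)$ along $\mathbb Q_\infty$, localized at the prime ideal $p\Lambda$. These modules have no $p$-torsion, so they are lattices in a common vector space.

**Lemma 6.2.** *For every $\mathcal M$ and every $\gamma'\in V^+\cap\mathcal M$, we have $z_{\gamma'}^+\in\mathcal H(\mathcal M)$.*

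*Proof.* This holds for $\mathcal L$ by (K2), and the assertion is invariant under scaling the lattice. So it suffices to pass from $\mathcal M$ to a stable sublattice $\mathcal M'$ with simple quotient.

If $\mathcal M'^+=p\mathcal M^+$, the assertion follows from $p\mathcal H(\mathcal M)\subset\mathcal H(\mathcal M')$.

Otherwise $\mathcal M'^+=\mathcal M^+$. Then $\psi=(\mathcal M/\mathcal M')(1)$ has order $p$, and the $(-1)$-eigenlattice of $\iota$ in $\mathcal M(1)$ maps to zero in $\psi$. It follows that $\psi(\iota)=1$, and that $H^1(\mathbb R,\mathcal M(1))\to H^1(\mathbb R,\psi)$ is zero. By Lemma 5.2(2), the map
$$\mathcal H(\mathcal M)\to H^1(G_\Sigma,\psi\langle\kappa^{-1}\rangle)$$
is zero. Hence $\mathcal H(\mathcal M')=\mathcal H(\mathcal M)$. ∎

We may therefore choose $\nu\in\Lambda\smallsetminus p\Lambda$ such that $\nu z_\gamma^+$ has coefficients in $T_pE$.

The involution $w$ acts on $V$ by a sign, and $\beta/\beta_X$ is a unit multiple of the Weil pairing. Let $\widehat E$ be the formal group of $E$ over $\mathbb Z_p$, and push the points of Proposition 3.2 forward along $\widehat J\to\widehat E$. Up to a unit, we obtain
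$$\partial(\nu\Phi)(x,y)=\langle\nu z_{\gamma,n},Q\rangle_E\quad\text{for some }Q\in\widehat E(\mathfrak m_n).\tag{6.2}$$
The right side is the $\mathbb Z_p$-valued local Tate pairing of $E$ over $K_n$.

### 6.3. The analytic assertion

By (6.2) and Lemma 6.1, the measure $\eta$ is $\mathbb Z_p$-valued and nonzero mod $p$.

The real parts of the Néron periods of $E$ form the group $\frac12\Omega_E\mathbb Z$. By Česnavičius's theorem [Ce1], the Manin–Stevens constant of $E$ is a $p$-adic unit, since $p^2\nmid N$. So (6.1) shows that, up to a unit,
$$\Phi(x)=\frac2{\Omega_E}\,\mathrm{Re}\int_\infty^xf\,\frac{dq}q.$$
Thus $L_p(E)$ is a unit multiple of the push-forward of $\frac12\eta$ to $\Gamma=\mathbb Z_p^\times/\{\pm1\}$. Since $\eta$ is even, this push-forward is the restriction of $\eta$ to $1+2p\mathbb Z_p$. It is integral and nonzero mod $p$. Hence $L_p(E)\in\Lambda\smallsetminus p\Lambda$.

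### 6.4. The algebraic assertion

Put $C=\widehat E[p]$ and $D=E[p]/C$. These are $G_{\mathbb Q_p}$-modules of order $p$, dual to each other under the Weil pairing. Since $\widehat E$ is $p$-divisible, the Kummer classes of its points come from $H^1(\,\cdot\,,C)$.

Let $z\in H^1(G_\Sigma,E[p]\langle\kappa^{-1}\rangle)$ be the reduction of $\nu z_\gamma^+$. We claim that
$$z\text{ has nonzero image in }H^1(\mathbb Q_p,D\langle\kappa^{-1}\rangle).\tag{6.3}$$

Suppose not. After multiplying $\nu$ by an element of $\Lambda\smallsetminus p\Lambda$, the image of $\nu z_{\gamma,n}$ in $H^1(K_n,D)$ vanishes for all $n$. Its reduction mod $p$ then comes from $H^1(K_n,C)$. Since $C$ is isotropic, (6.2) shows that $\partial(\nu\Phi)$ takes values in $p\mathbb Z_p$. This contradicts Lemma 6.1, and proves (6.3).

Let $\mathcal Z$ be the preimage of $\mathrm{Sel}_{p^\infty}(E/\mathbb Q_\infty)$ in the $\Sigma$-ramified cohomology of $E[p]$ over $\mathbb Q_\infty$. It surjects onto the $p$-torsion of the Selmer group. At real places its elements lie in the group $\mathcal C$ of Proposition 5.3.

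At $p$, its elements are Kummer classes of points over $K=\mathbb Q_p\mathbb Q_\infty$. The quotient of $E(K)$ by the points of $\widehat E$ is finite modulo $p$, because the residue field is $\mathbb F_p$ and the component groups in the tower are cyclic. So $\mathcal Z$ has finite image in $H^1(K,D)$.

Suppose that $\mathcal Z$ is infinite. By the comparison of coranks in Section 4, there is a nonzero class $y\in H^1(G_\Sigma,E[p]\langle\kappa\rangle)$ with
$$y_p\in H^1(\mathbb Q_p,C\langle\kappa\rangle),\qquad y_\infty\in\mathcal C\otimes\mathbb K.$$

The local invariants of $z\cup y$ vanish at the finite places other than $p$, because the local $H^1$ vanishes there. The invariant at $\infty$ vanishes because $z$ comes from $T_pE$. By reciprocity, the invariant at $p$ vanishes too.

The spaces $H^1(\mathbb Q_p,C\langle\kappa\rangle)$ and $H^1(\mathbb Q_p,D\langle\kappa^{-1}\rangle)$ are one-dimensional and dual to each other. So (6.3) forces $y_p=0$, that is, $y\in\mathcal S(E[p])$. Proposition 5.3 now gives $y=0$, a contradiction.

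Hence $\mathrm{Sel}_{p^\infty}(E/\mathbb Q_\infty)[p]$ is finite, and $X(E)$ is finitely generated over $\mathbb Z_p$. ∎

## References

[AS] A. Ash, G. Stevens, *Modular forms in characteristic ℓ and special values of their L-functions*, Duke Math. J. 53 (1986).

[BK] S. Bloch, K. Kato, *L-functions and Tamagawa numbers of motives*, The Grothendieck Festschrift I, Birkhäuser, 1990.

[BT] A. Burungale, Y. Tian, *A rank-zero 2-converse to the Gross–Zagier and Kolyvagin theorem for elliptic curves*, arXiv:2611.11566.

[Ce1] K. Česnavičius, *The Manin–Stevens constant in the semistable case*, arXiv:1604.02165.

[Ce2] K. Česnavičius, *The Manin constant in the semistable case*, Compos. Math. 154 (2018).

[CES] B. Conrad, B. Edixhoven, W. Stein, *J₁(p) has connected fibers*, Doc. Math. 8 (2003).

[Ch] A. Chakravarthy, *The Iwasawa μ-invariants of elliptic curves over Q*, arXiv:2408.07826.

[CLN] Z. Chi, S. Liu, P. Nie, *On the Manin constant*, arXiv:2610.25672.

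[CS] J. Coates, R. Sujatha, *Fine Selmer groups of elliptic curves over p-adic Lie extensions*, Math. Ann. 331 (2005).

[EPW] M. Emerton, R. Pollack, T. Weston, *Variation of Iwasawa invariants in Hida families*, Invent. Math. 163 (2006).

[FW] B. Ferrero, L. Washington, *The Iwasawa invariant μₚ vanishes for abelian number fields*, Ann. of Math. 109 (1979).

[Gr] R. Greenberg, *Iwasawa theory for elliptic curves*, Lecture Notes in Math. 1716 (1999).

[GV] R. Greenberg, V. Vatsal, *On the Iwasawa invariants of elliptic curves*, Invent. Math. 142 (2000).

[Ho] T. Honda, *On the theory of commutative formal groups*, J. Math. Soc. Japan 22 (1970).

[Iw] K. Iwasawa, *On the μ-invariants of $\mathbb Z_\ell$-extensions*, in Number Theory, Algebraic Geometry and Commutative Algebra, Kinokuniya, 1973.

[Ka1] K. Kato, *p-adic Hodge theory and values of zeta functions of modular forms*, Astérisque 295 (2004).

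[Ka2] K. Kato, *Lectures on the approach to Iwasawa theory for Hasse–Weil L-functions via $B_{\mathrm{dR}}$, I*, Lecture Notes in Math. 1553 (1993).

[Ki] M. Kisin, *Modularity of 2-adic Barsotti–Tate representations*, Invent. Math. 178 (2009).

[Ko] S. Kobayashi, *Iwasawa theory for elliptic curves at supersingular primes*, Invent. Math. 152 (2003).

[KS] M. Kim, H.-S. Sun, *Modular symbols and modular L-values with cyclotomic twists*, preprint.

[KW] C. Khare, J.-P. Wintenberger, *Serre's modularity conjecture I, II*, Invent. Math. 178 (2009).

[Li] B. Liehl, *On the group SL₂ over orders of arithmetic type*, J. Reine Angew. Math. 323 (1981).

[LY1] Z. Lin, M. Yin, *On Greenberg's conjecture for rational elliptic curves at Eisenstein primes*, arXiv:2609.40282.

[LY2] Z. Lin, M. Yin, *On conjectures of μ-invariant for Selmer groups at p = 2*, arXiv:2609.31527.

[MTT] B. Mazur, J. Tate, J. Teitelbaum, *On p-adic analogues of the conjectures of Birch and Swinnerton-Dyer*, Invent. Math. 84 (1986).

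[Pa] V. Paškūnas, *On the restriction of representations of GL₂(F) to a Borel subgroup*, Compos. Math. 143 (2007).

[Ru] K. Rubin, *Euler Systems*, Ann. of Math. Studies 147, 2000.

[St] G. Stevens, *Stickelberger elements and modular parametrizations of elliptic curves*, Invent. Math. 98 (1989).

[Va] L. Vaserstein, *On the group SL₂ over Dedekind rings of arithmetic type*, Mat. Sb. 89 (1972).
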